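# The MacPhersonian conjecture fails in every rank at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** The MacPhersonian MacP(r,n) is the poset of rank r oriented matroids on n elements. It was conjectured to be homotopy equivalent to the real Grassmannian Gr(r,n). We show that this fails for MacP(4,158), and that for each r ≥ 4 the total mod 2 Betti number of MacP(r,n) grows superexponentially in n. We also disprove Strausz's conjectures on the acyclic MacPhersonian and on spherical separoids. The proof applies Smith theory to an explicit construction and uses no computer calculation.

## 1. Introduction

We order oriented matroids by weak maps and identify a finite poset with its order complex. Put
$$\beta(X)=\sum_i\dim H_i(X;\mathbb F_2),\qquad\text{so that}\qquad \beta(\mathrm{Gr}(r,n))=\binom nr .$$
The MacPhersonian conjecture [Ma, MZ] asserts that $\mathrm{MacP}(r,n)\simeq \mathrm{Gr}(r,n)$.

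**Previous results.** The conjecture is elementary in rank 1. It was proved by Babson [Ba] in rank 2, and in a recent preprint of Dobbins [Do] in rank 3. A published proof of the general case was retracted [Bi]. Anderson and Davis [AD1, AD2] showed that the comparison map $\mathrm{Gr}(r,n)\to\mathrm{MacP}(r,n)$ is surjective in mod 2 cohomology, which gives $\beta(\mathrm{MacP}(r,n))\ge\binom nr$. Liu [L2] disproved the related extension space conjecture, and Gu and Knauer [GK] showed that mutation graphs can be disconnected. Neither result decides the MacPhersonian conjecture.

Strausz [St] studies the poset $\mathcal M_n^d$ of acyclic oriented matroids of rank $d+1$ on $n$ elements. His order is the circuit form of the weak-map order [BLSWZ, §7.7]. His Theorem W shows that the mod 2 cohomology ring of $\mathrm{Gr}(d,n-1)$ is a retract of that of $\mathcal M_n^d$, so $\beta(\mathcal M_n^d)\ge\binom{n-1}d$. His Conjecture I states that $\mathcal M_n^d\simeq\mathrm{Gr}(d,n-1)$. His Conjecture II, on spherical separoids, implies Conjecture I.

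**New results.** Both lower bounds are far from sharp.

**Theorem 1.** *For every $N\ge 8$,*
$$\beta\big(\mathrm{MacP}(4,6N+110)\big)\ \ge\ \big((N+4)!\big)^3 .$$
*Moreover:*

*(a) If $\min(r,n-r)\ge4$ and $\max(r,n-r)\ge154$, then $\beta(\mathrm{MacP}(r,n))>\binom nr$. In particular, $\mathrm{MacP}(r,n)$ is not homotopy equivalent to $\mathrm{Gr}(r,n)$.*

*(b) For fixed $r\ge4$, we have $\beta(\mathrm{MacP}(r,n))\ge n^{(1/2-o(1))n}$.*

By [Do], rank 4 is optimal. Together with [Ba, Do] and duality, Theorem 1 decides the conjecture for all but finitely many pairs of integers $(r,n)$.

**Theorem 2.** *If $d\ge311$ and $n\ge d+5$, then $\beta(\mathcal M_n^d)>\binom{n-1}d$. For fixed $n-d\ge5$, we have $\beta(\mathcal M_n^d)\ge n^{(1/4-o(1))n}$. In particular, Conjectures I and II of [St] are false.*

We make no claim about the stable space $\mathrm{MacP}(r,\infty)$.

**Method.** Smith's inequality bounds $\beta(\mathrm{MacP}(4,n))$ below by the total Betti number of the fixed poset of a 2-group. In Section 3 we choose a group action for which components of the lifting space of a graph produce homology in the fixed poset. In Section 4 we construct graphs whose lifting spaces have many components.

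The building block in Section 4 is a deterministic version of Liu's randomly perturbed periodic arrangement [L1, L2]. The new step there is to glue two blocks so that any degeneration of their distinguished triangles forces the entire lift to vanish.

## 2. Preliminaries

Signs are ordered by $0<+$ and $0<-$, and sign-valued functions are ordered pointwise. Thus $M'\le M$ means $\chi_{M'}\le\pm\chi_M$. We use three standard facts.

**(F1)** A nonzero alternating sign map $\chi$ is a chirotope if and only if its support is the set of bases of a matroid and it satisfies the three-term relations [BLSWZ, Thm. 3.6.2]. These say that the three signs
$$\chi(Z,a,e_i)\,\chi(Z,e_j,e_k),\qquad (i,j,k)\text{ a cyclic shift of }(1,2,3),$$
are all zero or include both $+$ and $-$.

**(F2)** Suppose $M'\le M$ have equal rank. Every nonzero covector $X$ of $M$ lies above a nonzero covector of $M'$, and likewise for vectors [BLSWZ, §7.7]. By composition there is a largest one, which we denote $X{\downarrow}M'$. If a signed permutation fixes $M'$ and sends $X$ to $\pm X$, then it multiplies $X{\downarrow}M'$ by the same sign.

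**(F3)** If an elementary abelian 2-group $H$ acts on a finite poset $Q$, then $\beta(Q)\ge\beta(Q^H)$. This is the Smith–Floyd inequality [Br, Ch. III], applied to one involution at a time. The fixed set of the order complex is the order complex of $Q^H$.

### Lifts of graphs

Graphs are loopless and may have parallel edges. A *cycle* is an oriented simple cycle, possibly a digon, regarded as a 1-chain. A *theta* is a union of three internally disjoint paths $p_1,p_2,p_3$ from one vertex to another.

A *lift* of a graph $\Gamma$ is a sign function $\sigma$ on cycles, with $\sigma(-C)=-\sigma(C)$, such that for every theta there are real numbers $a_1,a_2,a_3$ with
$$\sigma(p_i-p_j)=\operatorname{sign}(a_i-a_j).$$
We write $p>q$ when $\sigma(p-q)=+$. If $C$, $C'$ and $C+C'$ are the cycles of a theta, the definition gives:

**(θ)** If $\sigma(C)\in\{0,\sigma(C')\}$, then $\sigma(C+C')=\sigma(C')$.

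A lift is *generic* if it is nowhere zero. Let $L(\Gamma)$ be the poset of lifts that are not identically zero.

For finite $\Gamma$, fix a direction on each edge. Las Vergnas' extension theorem [BLSWZ, Thm. 7.1.8], in dual form, identifies lifts with the one-element liftings $\widehat M$ of the graphic oriented matroid. Indeed, its condition concerns restrictions of corank two, and among these only thetas impose a constraint. We normalize so that $(C,-\sigma(C))$ is a circuit of $\widehat M$ for every cycle $C$.

An edge $e=uv$ has two *darts*, $(e,u)$ and $(e,v)$, where $(e,v)$ means $e$ directed towards $v$. We also regard a cycle as a set of darts. Let $\mathbf b_v$ denote standard basis vectors.

**Lemma 3.** *Let $\sigma$ be a lift of a finite graph.*

*(a) On any subgraph with at most six edges there are positive weights $y$ on the darts such that $\sigma(C)=\operatorname{sign}(y^C-y^{-C})$ for all its cycles. Here $y^C=\prod_{h\in C}y_h$.*

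*(b) Let $y$ be nonnegative weights on the darts. There are nonnegative weights $y'$ whose support contains no $\sigma$-negative cycle, and which have the same sums as $y$ over the darts of each edge and over the darts pointing to each vertex.*

*Proof.* (a) The corresponding lifting has at most seven elements, so it is realizable [BLSWZ, §8.3]. A real representation of a graphic matroid is unique up to row operations and column scalings [Ox, §6.6]. Since the orientations agree, the scalings may be taken positive. The additional coordinate of the lifting therefore gives a linear function $w$ on 1-chains with $\sigma(C)=\operatorname{sign}w(C)$. Take $y_h=\exp w(h)$.

(b) Put $x_e=y_{(e,u)}+y_{(e,v)}$ and discard the edges with $x_e=0$. The point $\sum y_{(e,v)}\mathbf b_v$ lies in the zonotope $\sum_e x_e[\mathbf b_u,\mathbf b_v]$.

By the Bohne–Dress theorem [BLSWZ, Thm. 2.2.13], this zonotope is covered by tiles indexed by the covectors $(X,+)$ of $\widehat M$. In the tile of $X$, the summand of $e$ is replaced by its head if $X_e=+$ and by its tail if $X_e=-$. Writing our point as a point of such a tile gives $y'$.

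A cycle $C$ in the support of $y'$ has no sign opposite to that of $X$. If $\sigma(C)=-$, the circuit $(C,+)$ would not be orthogonal to $(X,+)$. ∎

## 3. From lifts to homology of the MacPhersonian

**Theorem 4.** *Let $\Gamma$ be a connected graph on $V=\{1,2,3,4\}$ with $m$ edges. If there are generic lifts $\sigma_1,\dots,\sigma_k$ in distinct components of $L(\Gamma)$, then*
$$\beta(\mathrm{MacP}(4,2m+4))\ge k.$$

### 3.1. Symmetric oriented matroids

Add a *root dart* $(v,v)$ for each vertex $v$. Let $D$ be the set of all darts, and $D_v$ the set of those with second entry $v$. Call $S\subseteq D$ *covering* if it meets every $D_v$.

The ground set $E$ consists of $V$ and two elements $e^+,e^-$ for every edge $e$. For $y\in\mathbb R^D$, let $R(y)$ be the $V\times E$ matrix with columns
$$v\mapsto y_{(v,v)}\mathbf b_v,\qquad e^\pm\mapsto y_{(e,u)}\mathbf b_u\pm y_{(e,v)}\mathbf b_v\quad(e=uv,\ u<v).$$
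Its rows are orthogonal, so it has rank 4 when the support of $y$ is covering. Let $M_0$ be the oriented matroid of $R(\mathbf 1)$. Its underlying matroid is signed-graphic in the sense of Zaslavsky [Za].

Changing the sign of $y_h$ transforms $R(y)$ by a signed permutation $\omega_h$ of the columns. These generate a group $W\cong(\mathbb Z/2)^D$, which acts on $\mathrm{MacP}(4,E)$. The element $g_v=\prod_{h\in D_v}\omega_h$ negates row $v$ and fixes every column not incident with $v$. Put
$$H=\langle g_1,g_2,g_3,g_4\rangle,\qquad Y=\mathrm{MacP}(4,E)^H .$$
The group $W/H$ acts on $Y$. No $\omega_h$ lies in $H$, because $|D_v|\ge2$.

Let $B$ be an ordered 4-subset of $E$. A *matching* of $B$ is a bijection $B\to V$ sending each element to an incident vertex. It determines a set of four darts. If $B$ has no matching, then $\det R(y)_B=0$.

If $B$ has a matching, view it as a graph in which the elements of $V$ mark roots. Each component is then a tree with one root, or has exactly one cycle and no root. Expanding along leaves gives
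$$\det R(y)_B=c_B\,y^{F_B}\prod_{C\in \mathcal Z^+(B)}(y^C+y^{-C})\prod_{C\in \mathcal Z^-(B)}(y^C-y^{-C}).\tag{1}$$
Here $c_B\neq0$, and $F_B$ is the set of darts common to all matchings. A pair $\{e^+,e^-\}$ contributes two equal terms, which are absorbed in $c_By^{F_B}$. Every other cycle of $B$ is a cycle of $\Gamma$, and is listed with one chosen orientation. It belongs to $\mathcal Z^-(B)$ exactly when it uses an even number of elements $e^+$.

Let $\sigma$ be a generic lift or the zero lift. Call a covering set $S$ *$\sigma$-admissible* if
$$C\subseteq S,\ \ -C\not\subseteq S\quad\Longrightarrow\quad\sigma(C)=+ .$$
For such $S$, define
$$\chi_{\sigma,S}(B)=\operatorname{sign}(c_B)\prod_{C\in \mathcal Z^-(B)}\sigma(C)$$
if $B$ has a matching contained in $S$, and $\chi_{\sigma,S}(B)=0$ otherwise.

**Lemma 5.** *The map $\chi_{\sigma,S}$ is the chirotope of an oriented matroid $M(\sigma,S)\in Y$. This oriented matroid is fixed by $\omega_h$ for each $h\notin S$.*

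*Proof.* Given at most six elements of $E$, choose positive $y$ as in Lemma 3(a) for their edges. Let $y_S$ agree with $y$ on $S$ and vanish elsewhere. By (1) and admissibility, $\chi_{\sigma,S}$ agrees on these elements with the signs of the minors of $R(y_S)$.

Hence $\chi_{\sigma,S}$ is alternating and satisfies the three-term relations. Since $W$ does not change the underlying edges, it also follows that $\chi_{\sigma,S}$ is negated by each $g_v$ and fixed by $\omega_h$ for $h\notin S$.

If $\sigma=0$, the support is the set of bases of $R(\mathbf 1_S)$. If $\sigma$ is generic, it is the set of bases of $R(y_S)$ for generic $y$. Now apply (F1). ∎

We have $M(0,D)=M_0$, and we write $M_\sigma=M(\sigma,D)$. Every $0$-admissible set is $\sigma$-admissible. Whenever the terms are defined,
$$M(\sigma,S')\le M(\sigma,S)\ \text{ for }S'\subseteq S,\qquad M(0,S)\le M(\sigma,S).\tag{2}$$

### 3.2. Above $M_0$

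**Lemma 6.** *There is an order-preserving map $Y_{>M_0}\to L(\Gamma)$ that sends $M_\sigma$ to $\sigma$ for every generic $\sigma\in L(\Gamma)$.*

*Proof.* Let $M\in Y$ have chirotope $\chi\ge\chi_{0,D}$. Each $g_v$ sends $\chi$ to $\pm\chi$ and negates $\chi_{0,D}$, so it negates $\chi$. If $x\in E$ is not incident with $v$, then $g_v$ fixes the tuple $(V\setminus v,x)$, and hence $\chi(V\setminus v,x)=0$. Since $V$ is a basis, each $e^\pm$ lies in the flat spanned by the ends of $e$.

For a cycle $C$ with ordered vertex set $U$, let $C^-$ be the tuple of its elements $e^-$. Order it so that the $U\times C^-$ minor of $R(y)$ is $y^C-y^{-C}$. Define
$$\sigma_M(C)=\chi(C^-,V\setminus U)\,\chi(U,V\setminus U).$$
This is order-preserving in $M$, and $\sigma_{M_\sigma}=\sigma$. The tuple $C^-$ lies in the flat spanned by $U$. Factoring $\chi$ into the chirotopes of the restriction to this flat and the contraction by it gives
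$$\chi(C^-,Z)=\sigma_M(C)\,\chi(U,Z)\tag{3}$$
for every tuple $Z$ of length $4-|U|$.

*The function $\sigma_M$ is a lift.* Consider a theta with paths $p_1,p_2,p_3$ starting at a vertex $a$, and let $e_i$ be the first edge of $p_i$. Let $Z$ consist of the elements $e^-$ for the remaining edges of the theta, together with the vertices outside the theta. Then $|Z|=2$.

The set $(Z,a,e_i^-)$ is a spanning rooted forest, so it is a basis of $M_0$. The set $(Z,e_j^-,e_k^-)$ contains the cycle $p_j-p_k$, and replacing this cycle by its vertex set also gives a spanning rooted forest. By (3), the three terms in (F1) are therefore
$$\kappa_i\,\sigma_M(p_j-p_k),$$
with nonzero signs $\kappa_i$ independent of $M$.

Take for $M$ the oriented matroids of the matrices $R(y)$ with $y>0$. Every nonconstant triple of nonzero signs then occurs as $(\sigma_M(p_j-p_k))_i$. The three terms are never all positive, so $\kappa_1=\kappa_2=\kappa_3$. For arbitrary $M$, the three-term relation is thus exactly the theta condition.

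*If $\sigma_M=0$, then $M=M_0$.* Let $B$ be a nonbasis of $M_0$. If $B$ has no matching, Hall's theorem gives a subset of $B$ spanned by fewer vertices than it has elements, so $B$ is dependent in $M$. Otherwise $B$ contains a copy of a cycle $C$ with an even number of elements $e^+$. Up to signs, this copy is an $H$-translate of $C^-$, which is dependent in $M$ by (3). So $M$ and $M_0$ have the same bases. ∎

### 3.3. Below $M_0$

Let $\mathcal F$ be the poset of $0$-admissible sets $S\ne D$, ordered by inclusion.

**Lemma 7.** *The map $\mathcal F\to Y_{<M_0}$, $S\mapsto M(0,S)$, has an order-preserving left inverse.*

*Proof.* Let $X_v$ be the sign vector of row $v$ of $R(\mathbf 1)$. The $H$-orbits in $E$, ignoring signs, are the sets $\{v\}$ and $\{e^+,e^-\}$. Those in the support of $X_v$ correspond to the darts $h\in D_v$. Let $Z_h$ be the part of $X_v$ on the orbit corresponding to $h$.

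Let $M'\in Y$ with $M'\le M_0$. By (F2), the covector $X_v{\downarrow}M'$ has nonempty $H$-invariant support. This support corresponds to a nonempty subset of $D_v$. Let $S(M')$ be the union of these four subsets.

*Claim: $X_v{\downarrow}M'$ is the only nonzero covector of $M'$ below $X_v$ with $H$-invariant support.*

Take distinct $h,h'\in S(M')\cap D_v$. The linear combination of the columns of $R(\mathbf 1)$ with coefficients $Z_h$ is a positive multiple of $\mathbf b_v$, and the same holds for $h'$. So $Z_h-Z_{h'}$ is a vector of $M_0$, and $H$ preserves it up to sign.

The vector $(Z_h-Z_{h'}){\downarrow}M'$ is nonzero, has invariant support, and is orthogonal to $X_v{\downarrow}M'$. It must therefore equal $Z_h-Z_{h'}$. By orthogonality, a covector as in the claim is nonzero on the orbit of $h$ if and only if it is nonzero on that of $h'$. This proves the claim.

The claim gives $S(M(0,S))=S$. Applied to $(X_v{\downarrow}M'){\downarrow}M''$, it gives $S(M'')\subseteq S(M')$ whenever $M''\le M'$ in $Y$.

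It remains to show that $S=S(M')$ lies in $\mathcal F$ when $M'<M_0$. The rows of $R(\mathbf 1_S)$ are covectors of $M'$. Suppose that $\det R(\mathbf 1_S)_B\ne0$. By (1), all nonzero terms of this determinant have the same sign, so every real matrix with the same sign pattern is nonsingular.

If $B$ contained a circuit of $M'$, sign orthogonality would let us rescale the entries of each row by positive numbers so as to annihilate that circuit's sign vector. This would give a singular matrix with the same sign pattern. Hence every basis of $R(\mathbf 1_S)$ is a basis of $M'$, and so also of $M_0$.

If $S=D$, this forces $M'=M_0$. If $C\subseteq S$ and $-C\not\subseteq S$, then $C^-$ is independent in $R(\mathbf 1_S)$ and dependent in $M_0$, which is impossible. Thus $S\in\mathcal F$. ∎

For a generic $\sigma\in L(\Gamma)$, let $\mathcal B_\sigma$ be the set of pairs $(\rho,S)$ such that $\rho\in\{0,\sigma\}$ and $S\ne D$ is $\rho$-admissible. Give it the product order. By (2), the map $\mathcal B_\sigma\to Y$, $(\rho,S)\mapsto M(\rho,S)$, is order-preserving.

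**Lemma 8.** *The poset $\mathcal F$ is a sphere of dimension $m+2$. The inclusion $\{0\}\times\mathcal F\to\mathcal B_\sigma$ is null-homotopic.*

*Proof.* Consider the product of simplices
$$\Delta=\Big\{y\in\mathbb R_{\ge0}^D:\ \sum_{h\in D_v}y_h=1\text{ for every }v\Big\}.$$
Its nonempty faces are $\Delta_S=\{y\in\Delta:\operatorname{supp}y\subseteq S\}$, for $S$ covering. Let $A$ be the set of vertices and edges of $\Gamma$. Define $\pi:\mathbb R^D\to\mathbb R^A$ by $\pi(y)_a=\sum_vy_{(a,v)}$. Since $\Gamma$ is connected, the polytope $\Pi=\pi(\Delta)$ has dimension $|A|-1=m+3$.

The preimage in $\Delta$ of the face of $\Pi$ maximizing $c\in\mathbb R^A$ is $\Delta_S$, where $S$ consists of the darts $(a,v)$ for which $c_a$ is maximal at $v$. This $S$ is $0$-admissible: if $C\subseteq S$, then $c$ weakly decreases around $C$, so it is constant on $C$, and $-C\subseteq S$.

Conversely, let $S$ be $0$-admissible. Let $\nu_v\ge1$ be the number of vertices reachable from $v$ along darts of $S$. If $e=uv$ and $(e,v)\in S$, then $\nu_u\ge\nu_v$, with equality exactly when $(e,u)\in S$. So we may put $c_a=\nu_v$ when $(a,v)\in S$, and $c_a=0$ when $a$ has no dart in $S$. This $c$ yields $S$. Hence $\mathcal F$ is the poset of nonempty proper faces of $\Pi$.

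Let $\mathcal K$ be the poset of covering sets containing no $\sigma$-negative cycle. These sets are $\sigma$-admissible and differ from $D$. They index the faces of a subcomplex $\Sigma\subseteq\Delta$. By Lemma 3(b), with the root coordinates kept fixed, $\pi:\Sigma\to\Pi$ is surjective.

It is also injective. If $y\ne y'$ in $\Sigma$ have the same image, then $y-y'$ is a nonzero circulation on $\Gamma$. The darts on which it is positive therefore contain a cycle $C$. Then $C\subseteq\operatorname{supp}y$ and $-C\subseteq\operatorname{supp}y'$, and one of these two cycles is negative, a contradiction.

Thus $\Sigma\cong\Pi$, and $\mathcal K$ is contractible. For $S\in\mathcal F$, the complex $\Sigma\cap\Delta_S$ is homeomorphic to a face of $\Pi$, so $\mathcal K_{\subseteq S}$ is contractible too.

By the carrier lemma [Bj, Lemma 10.1], there is a continuous map $\mathcal F\to\{\sigma\}\times\mathcal K$ that sends each simplex with top vertex $S$ into $\{\sigma\}\times\mathcal K_{\subseteq S}$. It is null-homotopic. This map and the inclusion are both carried by the cones $(\mathcal B_\sigma)_{\le(\sigma,S)}$, so they are homotopic. ∎

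### 3.4. Proof of Theorem 4

We use simplicial chains over $\mathbb F_2$ and write $*$ for the join. Summing over a reflection group to cancel boundaries, as we do below, is a familiar device; compare [Da].

The stabilizers of $M_0$ and of $M_\sigma$ in $W/H$ are trivial. Indeed, every class has a representative involving no root darts. If this representative is not the identity, it changes a signed fundamental circuit with respect to the basis $V$.

On the other hand, every simplex in the image of $\mathcal B_\sigma$ is fixed pointwise by a nontrivial element of $W/H$. One takes $\omega_h$ with $h$ outside the largest set $S$ of the chain. In particular, no vertex of such a simplex is a translate of $M_0$ or $M_\sigma$.

Let $s$ be the image in $Y_{<M_0}$ of the fundamental cycle of $\mathcal F$. Its homology class there is nonzero by Lemma 7. By Lemma 8, $s=\partial c_j$ for a chain $c_j$ in the image of $\mathcal B_{\sigma_j}$. Put
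$$u_j=(s*M_0+c_j)*M_{\sigma_j},\qquad z_j=\sum_{\omega\in W/H}\omega\,(u_j+u_1).$$
Then $\partial u_j=s*M_0+c_j$, so $\partial z_j=\sum_\omega\omega(c_j+c_1)$. This sum vanishes, because every simplex of $c_j+c_1$ has a stabilizer of even order. Hence $z_j$ is an $(m+4)$-cycle of $Y$.

The simplices of $z_j$ that contain $M_0$ sum to $s*M_0*(M_{\sigma_j}+M_{\sigma_1})$. The link of $M_0$ in $Y$ is $Y_{<M_0}*Y_{>M_0}$. By the Künneth formula for joins, the image of $[z_j]$ in the local homology of $Y$ at $M_0$ is therefore
$$[s]\otimes[M_{\sigma_j}+M_{\sigma_1}]\ \in\ \widetilde H_{m+2}(Y_{<M_0})\otimes\widetilde H_0(Y_{>M_0}).$$

By Lemma 6, the $M_{\sigma_j}$ lie in distinct components of $Y_{>M_0}$. So these images are linearly independent for $2\le j\le k$. Counting $H_0(Y)$ as well gives $\beta(Y)\ge k$, and (F3) finishes the proof. ∎

## 4. Graphs with many components of lifts

**Theorem 9.** *For every $N\ge8$ there is a connected graph $\Gamma_N$, with four vertices and $3N+53$ edges, that has generic lifts in at least $((N+4)!)^3$ distinct components of $L(\Gamma_N)$.*

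### 4.1. A periodic lift

Let $\Lambda$ be the infinite graph on $\{1,2,3,4\}$ with an edge $ij_k$ for each $i<j$ and each $k\in\mathbb Z$. Traversed from $i$ to $j$, this edge has *gain* $w=k$. Extend $w$ linearly to 1-chains.

For $x\in\mathbb Z^4$, the six edges $ij_{x_j-x_i}$ form a complete graph $K(x)$, all of whose cycles have gain zero. Let $t_l(x)$ be its triangle omitting the vertex $l$. This triangle does not depend on $x_l$. Orient the triangles as the boundary of a fixed oriented tetrahedron, so that
$$t_1(x)+t_2(x)+t_3(x)+t_4(x)=0.$$

Give the edges the signs
$$\varepsilon(12_k)=\varepsilon(34_k)=(-1)^{\lfloor k/2\rfloor},\qquad \varepsilon(13_k)=\varepsilon(24_k)=(-1)^k,\qquad \varepsilon(14_k)=\varepsilon(23_k)=1 .$$
Writing $\varepsilon_{ij}$ for the signs of the edges of $K(x)$, put
$$s_1=-\varepsilon_{23}\varepsilon_{24}\varepsilon_{34},\quad s_2=\varepsilon_{13}\varepsilon_{14}\varepsilon_{34},\quad s_3=\varepsilon_{12}\varepsilon_{14}\varepsilon_{24},\quad s_4=\varepsilon_{12}\varepsilon_{13}\varepsilon_{23}.$$
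This is Liu's rule [L1, §4], with periodic signs in place of random ones. Since $s_1s_2s_3s_4=-1$, exactly one $s_l$ differs from the other three. Call this index $l$ the *type* of $x$.

The four types correspond bijectively to the four values of
$$(s_2s_4,\ s_3s_4)=(\varepsilon_{12}\varepsilon_{34},\ \varepsilon_{13}\varepsilon_{24}).$$
Increasing a coordinate of $x$ by 1 negates the second entry. Increasing it by 2 negates only the first. Hence:

**(∗)** *Any four consecutive points on a coordinate line have all four types.*

Let $f_x$ be the linear function on the cycle space of $K(x)$ with $f_x(t_l)=3s_l$ when $l$ is the type of $x$, and $f_x(t_i)=s_i$ otherwise. It exists because these four values sum to zero. On the quadrilaterals $t_i+t_j$ it takes the values $\pm2$. Define
$$\lambda(C)=\begin{cases}\operatorname{sign}w(C)&\text{if }w(C)\ne0,\\ \operatorname{sign}f_x(C)&\text{if }C\text{ lies in }K(x).\end{cases}$$
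Every cycle of gain zero lies in some $K(x)$. The definition is unambiguous, since a quadrilateral determines $K(x)$, and $s_l$ depends only on the edges of $t_l$.

The function $\lambda$ is a generic lift. If the three paths of a theta have equal gains, the theta lies in some $K(x)$, and $f_x$ orders them. Otherwise the gains order the paths with at most one tie, and either way of breaking that tie is consistent.

A *box* $\Omega\subset\mathbb Z^4$ is a product of four finite intervals, each containing at least four integers. Put
$$\Lambda_\Omega=\bigcup_{x\in\Omega}K(x),\qquad T_\Omega=\{t_l(x):x\in\Omega,\ 1\le l\le4\}.$$

**Lemma 10.** *Let $\tau$ be a lift of $\Lambda_\Omega$ with $\tau(t)\in\{0,\lambda(t)\}$ for all $t\in T_\Omega$.*

*(a) If $\tau$ vanishes on one member of $T_\Omega$, it vanishes on all of them.*

*(b) If $\tau$ vanishes on $T_\Omega$ and on one digon $ij_{k+1}-ij_k$, it vanishes on all digons.*

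*Proof.* (a) Call $x$ *dead* if $\tau$ vanishes on its four triangles. Suppose that $x$ has type $l$ and $\tau(t_l)=0$, and let $i,j,k$ be the other indices. By (θ),
$$\tau(t_i)=\tau(t_l+t_i)=-\tau(t_j+t_k).$$
The left side lies in $\{0,-s_l\}$ and the right side in $\{0,s_l\}$. Hence $x$ is dead.

First let all sides of $\Omega$ have four points. Call a line in direction $l$ *null* if $\tau$ vanishes on its common triangle $t_l$. By (∗), a null line in direction $l$ contains a point of type $l$, and this point is dead. This gives an injection from null lines to dead points.

Each dead point lies on four null lines, and each line has four points. Counting incidences between dead points and null lines gives
$$4\cdot\#\{\text{dead points}\}\le4\cdot\#\{\text{null lines}\}\le4\cdot\#\{\text{dead points}\}.$$
So every point of every null line is dead. The set of dead points is then nonempty and closed under changing one coordinate, so it is all of $\Omega$. A general box is covered by overlapping boxes of this size, and (a) follows.

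(b) By (θ), replacing an edge by a parallel edge with which it forms a zero digon does not change the sign of a cycle.

A step $x\to x+\mathbf b_j$ in $\Omega$ changes the three edges at $j$, and so determines three digons. Comparing the zero triangles before and after the step shows that if one of these digons is zero, then all three are. Call the step *null* in that case.

For $i\ne j$, the steps in direction $j$ from $x$ and from $x+\mathbf b_i$ share a digon. So nullity depends only on $(j,x_j)$. The steps
$$x\to x+\mathbf b_j\qquad\text{and}\qquad x+\mathbf b_j\to x+\mathbf b_j+\mathbf b_i$$
also share a digon. So nullity for $(j,x_j)$ is equivalent to nullity for $(i,x_i)$, for all $i\neq j$ and all nonmaximal $x_i,x_j$. Thus all steps are null if one is. Every digon of consecutive edges occurs in a step, and (b) follows. ∎

The next lemma uses a directed cycle as an obstacle, as in the theory of non-Euclidean oriented matroid programs; compare [MR].

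**Lemma 11.** *Let $\mathcal U$ be the poset of lifts of $\Lambda_\Omega$ that agree with $\lambda$ on $T_\Omega$. Every lift in the component of $\lambda$ in $\mathcal U$ orders each class of parallel edges by gain.*

*Proof.* Let $e=ij_k$ and $e'=ij_{k+1}$ be edges of $\Lambda_\Omega$, and let $a,b$ be the other two vertices. Fix coordinates $x_i,x_j$ of a point of $\Omega$ with $x_j-x_i=k$. Consider the two-edge paths from $i$ to $j$ in $K(x)$, as $x_a$ and $x_b$ vary in the box. Call such a path $p$ *high* if $\lambda(p-e)=+$.

High paths exist. As $x_a$ varies, the signs $\varepsilon_{ia}$ and $\varepsilon_{aj}$ have different minimal periods among $1,2,4$, so their product takes both values.

Let $p$ be high, say through $a$. By (∗), choose $x_b$ so that $x$ has type $b$, and let $p'$ be the path through $b$ in $K(x)$. For some sign $\eta$,
$$p-e=\eta t_b,\qquad e-p'=\eta t_a,\qquad p-p'=-\eta t_i-\eta t_j .$$
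Since $\eta t_b$ is positive and $x$ has type $b$, the triangles $-\eta t_a$, $-\eta t_i$ and $-\eta t_j$ are positive. So $p'$ is high, and $p>p'$ for every lift in $\mathcal U$.

Iterating gives a cyclic sequence of high paths
$$p_1>p_2>\dots>p_s>p_1,$$
valid throughout $\mathcal U$, in which consecutive paths are internally disjoint.

Suppose that $\tau\in\mathcal U$ has $\tau(e'-p_1)=0$. Then (θ) gives successively $e'>p_2,\ \dots,\ e'>p_s,\ e'>p_1$, a contradiction. So $\tau(e'-p_1)$ is never zero on $\mathcal U$, and is therefore constant on components. It is positive at $\lambda$, since the gain is 1. On the component of $\lambda$ we thus have $e'>p_1>e$, and hence $e'>e$. ∎

### 4.2. Gluing two boxes

Fix $N\ge8$. The graph $\Gamma_N$ has the following $3N+53$ edges:

* *core* edges $23_k$ and $24_k$ for $-N\le k\le3$, and $34_k$ for $|k|\le3$;
* *red* edges $13_k$ and $14_k$ for $|k|\le3$;
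* *blue* edges, which are second copies of $13_k$ and $14_k$ for $|k|\le3$;
* *direct* edges $d_k$ from 1 to 2, for $-3\le k\le N+6$.

The non-direct edges keep their gains $w$.

Let $\Gamma_R$ be obtained by deleting the blue edges, and $\Gamma_B$ by deleting the red edges. Define maps $\iota_R:\Gamma_R\to\Lambda$ and $\iota_B:\Gamma_B\to\Lambda$ by sending each non-direct edge to the edge of the same name, and by
$$\iota_R(d_k)=12_k,\qquad \iota_B(d_k)=\begin{cases}12_{k-N-2}&\text{if }k\le N-1,\\ 12_{k-N-3}&\text{if }k\ge N.\end{cases}$$
The only identification is $\iota_B(d_{N-1})=\iota_B(d_N)=12_{-3}$. Every direct edge $d$ satisfies
$$w(\iota_Rd)-w(\iota_Bd)\ge10.\tag{4}$$

On cycles of $\Gamma_R$ and of $\Gamma_B$, define $\sigma$ by pulling back $\lambda$, with the additional convention $d_N>d_{N-1}$ in $\Gamma_B$. A cycle common to both graphs is a core cycle or a digon of direct edges, and the two definitions agree on it.

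This gives a lift on each of the two graphs. The only thetas not embedded in $\Lambda$ are those of $\Gamma_B$ containing both $d_{N-1}$ and $d_N$. In such a theta, the third path compares in the same way with these two edges.

The remaining cycles are *mixed*: they contain one red edge, one blue edge, and no direct edge. Orient them to leave vertex 1 along the blue edge. There are two kinds.

* A *short* mixed cycle avoids vertex 2. We declare it positive.
* A *long* mixed cycle has the form $q-p$, where $p$ and $q$ are two-edge paths from 1 to 2, starting with a red and a blue edge respectively. We declare it negative if some direct edge $d$ satisfies $p>d>q$, and positive otherwise. We call such a $d$ a *witness*.

A short mixed cycle has at most three edges, each with gain of absolute value at most 3. A witness gives $w(p)\ge w(\iota_Rd)$ and $w(\iota_Bd)\ge w(q)$. Using (4), we obtain for mixed cycles $Q$:
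$$w(Q)\ge-9\ \text{ if $Q$ is short},\qquad w(Q)\le-10\ \text{ if $Q$ is negative}.\tag{5}$$

**Lemma 12.** *The function $\sigma$ is a generic lift of $\Gamma_N$.*

*Proof.* It is nowhere zero, so we must show that no theta has cyclically ordered paths. We may assume that the theta contains both a red and a blue edge.

*Case 1: the theta has no direct edge.* It then has exactly two mixed cycles $Q$ and $Q'$, and its third cycle is $Q'-Q$. Up to interchanging $Q$ and $Q'$, a violation means that $Q$ and $Q'-Q$ are negative while $Q'$ is positive. In particular, $Q=q-p$ is long and has a witness $d$.

If $Q'$ is short, (5) gives $w(Q'-Q)>0$. So $Q'-Q$ is positive, a contradiction.

If $Q'$ is long, it differs from $Q$ by replacing one edge with a parallel edge. If $Q'=q-p'$, the digon $p'-p$ is positive, and (θ) in $\Gamma_R$ gives $p'>d$. If $Q'=q'-p$, the digon $q-q'$ is positive, and (θ) in $\Gamma_B$ gives $d>q'$. In both cases $d$ is a witness for $Q'$, a contradiction.

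*Case 2: the theta contains a direct edge $d$.* Its three paths $p,q,r$ then start at vertex 1, with a red edge, a blue edge and $d$ respectively.

Suppose $r=d$. If $p>d>q$, then $p>q$ by definition. The other cyclic order is $q>d>p>q$. It requires a witness $d'$ with $p>d'>q$. Then $d>p>d'$ in $\Gamma_R$ and $d'>q>d$ in $\Gamma_B$. This is impossible, because the two graphs order the direct edges in the same way.

Suppose $r\ne d$. Then vertex 2 is interior to $r$, so $q-p$ is short and $q>p$. A violation would require $p>r>q$. This gives $w(p)\ge w(\iota_Rr)$ and $w(\iota_Br)\ge w(q)$. By (4), $w(q-p)\le-10$, contrary to (5). ∎

### 4.3. Proof of Theorem 9

Consider the integer boxes
$$\Omega_R=[0,3]\times[0,N]\times[0,3]\times[0,3],\qquad \Omega_B=[0,3]^4 .$$
Via $\iota_R$, the graph $\Gamma_R$ contains a copy $G_0$ of $\Lambda_{\Omega_R}$. Via $\iota_B$, the graph $\Gamma_B$ contains two copies $G_1$ and $G_2$ of $\Lambda_{\Omega_B}$, which use $d_{N-1}$ and $d_N$ respectively for the edge $12_{-3}$.

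These three graphs cover $\Gamma_N$, and $\sigma$ restricts to $\lambda$ on each. Let $T$ be the union of their three sets of distinguished triangles.

*Claim: if a lift $\tau$ satisfies $\tau(t)\in\{0,\sigma(t)\}$ on $T$ and vanishes on one member of $T$, then $\tau=0$.*

The three graphs share the core triangles $t_1(x)$, for $x\in\Omega_B$. So Lemma 10(a) shows that $\tau$ vanishes on all of $T$.

The copies of $t_4(3,0,0,0)$ in $G_1$ and $G_2$ differ only in using $d_{N-1}$ or $d_N$. Hence $\tau(d_N-d_{N-1})=0$. In $G_0$ this is the digon $12_N-12_{N-1}$, so Lemma 10(b) shows that all digons of $G_0$ are zero. These include the core digons of $G_1$ and $G_2$, so the same lemma shows that all digons of $G_1$ and $G_2$ are zero.

Call parallel edges *equivalent* if they are equal or form a zero digon. This relation is transitive by (θ). All direct edges are equivalent, because $G_0$ and $G_1$ share $d_{N-1}$ and together contain every direct edge.

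A red edge and a parallel blue edge lie in zero triangles through vertex 2, whose other edges are pairwise equivalent. So these two edges are equivalent too. Thus any two parallel edges are equivalent. It follows that every triangle is zero. Adding a chord and applying (θ) shows that every quadrilateral is zero. This proves the claim.

Now put
$$\mathcal E=\{\tau\in L(\Gamma_N):\ \tau|_T=\sigma|_T\}.$$
This set is closed upwards, and by the claim it is closed downwards in $L(\Gamma_N)$. It therefore contains the component of $\sigma$. By Lemma 11, all lifts in this component order the parallel edges of $G_0$ as $\sigma$ does.

The parallel classes $12$, $23$ and $24$ of $G_0$ each have $N+4$ edges. Permuting the edges within these classes gives $((N+4)!)^3$ automorphisms of $\Gamma_N$. They carry the component of $\sigma$ to components on which these edges have pairwise different orders. Those components are therefore distinct, and each contains a generic lift. ∎

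## 5. Proofs of the main theorems

### Proof of Theorem 1

The first assertion follows from Theorems 4 and 9, since $2(3N+53)+4=6N+110$. Write $b(r,n)=\beta(\mathrm{MacP}(r,n))$. For $N=8$ we obtain
$$b(4,158)\ \ge\ (12!)^3\ >\ 10^{26}\ >\ \binom{158}4 .$$

Reorienting the last element is an involution of $\mathrm{MacP}(r,n)$. It fixes a chirotope exactly when that element is a loop, and negates it exactly when that element is a coloop. For $0<r<n$, the fixed poset is thus the disjoint union of $\mathrm{MacP}(r,n-1)$ and $\mathrm{MacP}(r-1,n-1)$. By (F3),
$$b(r,n)\ge b(r,n-1)+b(r-1,n-1).$$

Also $b(0,n)=b(n,n)=1$. Hence both $b(r,n)$ and the excess $b(r,n)-\binom nr$ are nonnegative, and nondecreasing in each of the parameters $r$ and $n-r$. Together with the duality $b(r,n)=b(n-r,n)$, this proves (a).

For (b), use $b(r,n)\ge b(4,n-r+4)$, take $N=n/6-O(1)$, and apply Stirling's formula. ∎

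### Proof of Theorem 2

Let $\mathrm{TC}(\ell,n)$ be the poset of totally cyclic oriented matroids of rank $\ell$ on $n$ elements, and put $a(\ell,n)=\beta(\mathrm{TC}(\ell,n))$. Duality gives $\mathcal M_n^d\cong\mathrm{TC}(n-d-1,n)$.

*Step 1: $a(\ell,2k)\ge b(\ell,k)$.*

Take the ground set $\{1,1',\dots,k,k'\}$, and let $t$ interchange each $i$ with $i'$. Call $M$ *doubled* if $tX=-X$ for every covector $X$. Equivalently, the positive sign vector on $\{i,i'\}$ is a vector of $M$ for every $i$. The doubled oriented matroids form a copy of $\mathrm{MacP}(\ell,k)$ in $\mathrm{TC}(\ell,2k)^t$. By (F3), it suffices to show that this copy is a union of components.

Let $M'\le M$ be fixed by $t$. If $M$ is doubled, then (F2), applied to the positive vectors on the pairs $\{i,i'\}$, shows that $M'$ is doubled.

Suppose $M$ is not doubled. Composing a suitable covector with its image under $t$ gives a covector $X$ with $X_i=X_{i'}=+$ for some $i$. Choose such an $X$ for which the set $J$ of positions where $X$ and $tX$ have opposite signs is smallest.

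If $j\in J$, covector elimination gives a covector $Z$ with $Z_j=0$ that agrees with $X\circ tX$ outside $J$. The set $J$ is $t$-invariant, and $Z$ agrees with $tZ$ outside it. Also $Z_i=Z_{i'}=+$. This contradicts the choice of $X$.

So $J$ is empty, and $X\circ tX$ is a nonzero covector fixed by $t$. By (F2), $M'$ also has a nonzero covector fixed by $t$, so $M'$ is not doubled. This proves Step 1.

*Step 2: $a(\ell,n)\ge a(\ell,n-1)+a(\ell-1,n-1)$ for $1\le\ell\le n-2$.*

Now let $t$ transpose the last two elements. The fixed poset is the disjoint union of the parts where $\chi\circ t=\chi$ and where $\chi\circ t=-\chi$.

In the first part, the last element duplicates the preceding one. Deleting it identifies this part with $\mathrm{TC}(\ell,n-1)$.

In the second part, the dual chirotope is fixed by $t$, because $t$ is an odd permutation. Deleting the duplicate in the dual identifies this part with the acyclic oriented matroids of rank $n-\ell$ on $n-1$ elements, and hence with $\mathrm{TC}(\ell-1,n-1)$. Now apply (F3).

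*Conclusion.* Since $a(0,n)=a(n-1,n)=1$, Step 2 shows that $a(\ell,n)$ and the excess $a(\ell,n)-\binom{n-1}\ell$ are nonnegative, and nondecreasing in each of $\ell$ and $d=n-\ell-1$. By Step 1,
$$a(4,316)\ge b(4,158)>10^{26}>\binom{315}4 .$$
So the excess is positive whenever $\ell\ge4$ and $d\ge311$. The asymptotic bound follows from Step 1, monotonicity and Theorem 1(b). ∎
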